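# GENERIC DIVISION ALGEBRAS OF CUBE-FREE DEGREE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the center of the generic division algebra of degree $n$ over an infinite field containing a primitive $n$th root of unity. We prove that if $n$ is cube-free, then $Z$ is $p$-retract rational for every prime $p$. Hence $Z$ has trivial unramified cohomology in all degrees, and its smooth projective models are universally $CH_0$-trivial. The same holds for the generic algebras of degree $n$ and any prescribed exponent. The main step is to show that every central simple algebra of degree $p^2$ lifts over local rings after a scalar extension of degree prime to $p$.

---

Throughout, $F$ is an infinite field, all rings are $F$-algebras, and $r\ge 2$ is a fixed integer. The group $PGL_n$ acts on $V=M_n(F)^r$ by simultaneous conjugation, and the invariant field $Z=Z(F,n,r)$ is the center of the generic division algebra $UD=UD(F,n,r)$. Procesi asked whether $Z$ is rational over $F$.

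The answer is yes for $n\le 4$ by work of Procesi and Formanek (see [Fo]), and for $n=5$ by a recent theorem of Belmans [B]. Bessenrodt and Le Bruyn [BL] proved stable rationality for $n=5,7$. Saltman [S] proved retract rationality for prime $n$, and this extends to all $n$ that are squarefree or twice squarefree. For arbitrary $n$ and $F=\mathbb C$, he showed that the unramified cohomology of $Z$ vanishes in degrees 2 and 3 ([S1], [S2]). None of the rationality results covers a degree divisible by the square of an odd prime. We will treat all cube-free degrees, one prime at a time.

It is useful to keep track of the exponent. For $e$ dividing $n$, let $\mathcal A_{e,n}$ be the class of Azumaya algebras $A/R$ of degree $n$ such that $A^{\otimes e}$ is a matrix algebra. The associated field $Z_e=Z_e(F,n,r)$ is the function field of the Severi–Brauer variety of $UD^{\otimes e}$. In characteristic not 2, the field $Z_2$ is stably isomorphic to the centers of the generic algebras with orthogonal or symplectic involution [BS]. Saltman and Tignol [ST] proved that it is retract rational for $n=8m$, $m$ odd. Degree 8 is the first in which algebras of exponent 2 need not be products of quaternion algebras. For odd exponent $p$, indecomposable algebras appear in degree $p^2$ [T]. The case $(e,n)=(p,p^2)$ of our theorem is thus an odd counterpart of [ST].

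Following Merkurjev [M1], we call the function field of an $F$-variety $X$ **$p$-retract rational** if there is a dominant morphism $U\to X$, with $U$ rational, whose generic fiber has a dense set of closed points of degree prime to $p$. Retract rational fields have this property for every $p$.

As in [ST], we work with algebras rather than with their centers. Let $K$ be a field and let $A/K$ be in $\mathcal A_{e,n}$. We call $A$ **liftable** if, for every local ring $T$ with residue field $K$, there is an $A'/T$ in $\mathcal A_{e,n}$ with $A'\otimes_TK\cong A$. In this language two of the results above read as follows (see [LN], section 11, for the translation).

**Theorem 1** ([S], [ST]). *Let $A$ be a central simple algebra over a field. Then $A$ is liftable if it lies in $\mathcal A_{p,p}$ with $p$ prime, or if the characteristic is not 2 and it lies in $\mathcal A_{2,8m}$ with $m$ odd.*

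We need some facts about fields. A field $K$ is **$p$-special** if all its finite extensions have $p$-power degree. Every field has a $p$-special algebraic extension whose finite subextensions have degree prime to $p$. A $p$-special field is ample, by a result of Colliot-Thélène and Jarden [J]. This means that a $K$-scheme of finite type with a $K((\tau))$-point has a $K$-point. It implies that the $K$-points of a smooth irreducible $K$-variety are dense if there is one. For $d\geq 0$ set
$$\Omega_d=K((\tau_1))\cdots((\tau_d)).$$
Laurent series fields are also ample. So when $K$ is $p$-special, a $K$-scheme of finite type with an $\Omega_d$-point has a $K$-point.

**Lemma 2.** *Let $A/K$ be in $\mathcal A_{e,n}$, with $K$ a field.*

*(a) $A$ is liftable if and only if there are a localized polynomial ring $R=F[x_1,\dots,x_N](1/s)$, an algebra $B/R$ in $\mathcal A_{e,n}$, and a map $\phi:R\to K$ with $A\cong B\otimes_\phi K$.*

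*(b) If $K$ is $p$-special and $A\otimes_K\Omega_d$ is liftable, then $A$ is liftable.*

*Proof.* (a) A map $\phi:R\to K$ lifts to any local ring with residue field $K$, which gives one implication. Conversely, $K$ is the residue field of a localization $T$ of a polynomial ring in possibly infinitely many variables. The ring $T$ is a directed union of rings $R$ as in the statement. A lift of $A$ to $T$, together with a splitting of its $e$th tensor power, is defined over one of them.

(b) Choose $B/R$ for $A\otimes_K\Omega_d$ as in (a). Over $R\otimes_FK$, form the scheme of isomorphisms between $B\otimes_FK$ and $R\otimes_F A$. It is of finite type over $K$ and has an $\Omega_d$-point. So it has a $K$-point, and (a) applies. ∎

The next result passes from lifting to the centers. Its first part is a $p$-local form of Saltman's criterion (compare [M1]). Its second part is a formal consequence, recorded in characteristic 0 in [CT]. We include the short proofs.

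**Theorem 3.** *(a) Suppose every algebra in $\mathcal A_{e,n}$ over a $p$-special field is liftable. Then $Z_e$ is $p$-retract rational. If $e=n$, so is $Z$.*

*(b) Suppose $L/F$ is $p$-retract rational for every prime $p$. Then $M(F)\to M(L)_{nr}$ is bijective for every cycle module $M$ over $F$. In particular, the unramified Galois cohomology of $L/F$, with torsion coefficients prime to the characteristic, comes from $F$ in every degree. Every smooth projective model of $L$ is universally $CH_0$-trivial.*

*Proof.* (a) Let $V^\circ\subset V$ be the open set of tuples that generate $M_n$. It is a $PGL_n$-torsor over a model $X$ of $Z$, and $X$ classifies Azumaya algebras of degree $n$ with a generating $r$-tuple. Let $X_e\to X$ be the Severi–Brauer scheme of the $e$th tensor power of the tautological algebra, so that $F(X_e)=Z_e$.

Let $K/Z_e$ be a $p$-special algebraic extension whose finite subextensions have degree prime to $p$. Choose $B/R$ for $UD\otimes_ZK$ as in Lemma 2. After localizing $R$, we may assume that $B$ is free. Let $U$ parametrize triples consisting of a point of $\operatorname{Spec}R$, a generating $r$-tuple of $B$, and a point of the Severi–Brauer scheme of $B^{\otimes e}$. Then $U$ is open in
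$$\operatorname{Spec}R\times\mathbb A^{rn^2}\times\mathbb P^{n^e-1},$$
so it is rational.

The natural map $U\to X_e$ is smooth. Indeed, over an étale cover $R'$ of $R$ on which $B$ is a matrix algebra, it becomes the projection $\operatorname{Spec}R'\times(V^\circ\times_XX_e)\to X_e$. Its generic fiber is irreducible and has a $K$-point by the choice of $B$. As $K$ is ample, the images of the $K$-points are dense in this fiber, and they have degree prime to $p$. For $e=n$ the same argument works with $X$ in place of $X_e$.

(b) Let $\alpha\in M(L)$ be unramified. Fix $p$ and take $U\to X$ as in the definition, with $U$ and $X$ smooth. The pullback of $\alpha$ to $F(U)$ is unramified, so it comes from some $\alpha_p\in M(F)$ [R1]. Restrict to a point of the generic fiber of degree $m_p$ prime to $p$, and corestrict to $L$. This gives $m_p(\alpha-\alpha_p)=0$. The integers $m_p$ have no common factor, so $\alpha$ comes from $M(F)$. Injectivity holds because $L\subset F(U)$. The last assertion is equivalent to the first by [M2], Theorem 2.11. ∎

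Here is the main result.

**Theorem 4.** *Let $n$ be cube-free, let $e$ divide $n$, and suppose $F$ contains a primitive $n$th root of unity. Let $p$ be any prime.*

*(a) Every central simple algebra in $\mathcal A_{e,n}$ becomes liftable over a finite extension of degree prime to $p$.*

*(b) The fields $Z(F,n,r)$ and $Z_e(F,n,r)$ are $p$-retract rational over $F$.*

*Consequently these fields have trivial unramified cohomology in all degrees, and their smooth projective models are universally $CH_0$-trivial.*

By Lemma 2(a) and Theorem 3, it suffices to lift an algebra $A/K$ in $\mathcal A_{e,n}$ with $K$ $p$-special. Such an algebra has $p$-power index. It is split if $p\nmid e$. If its index is at most $p$, it is liftable by Theorem 1. Otherwise it is a matrix algebra over a division algebra of degree $p^2$, and it is enough to lift the latter. So from now on we assume that
$$n=p^2,\qquad e\in\{p,p^2\},$$
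and that $F$ contains a primitive $p^2$th root of unity $\omega$. Put $\zeta=\omega^p$.

A division algebra of degree $p^2$ over a $p$-special field need not be cyclic. Our plan is to modify it by operations that do not affect liftability. Each operation has one free parameter, and $p-1$ of them in succession give a family of dimension $p-1$. An intersection number modulo $p$ then forces some member of the family to be of a kind that we can lift directly.

Two ingredients have earlier sources. The elements $x$ and $y$ below are those used by Rowen and Saltman [RS] to find a bicyclic maximal subfield after an extension of degree prime to $p$. The use of towers of projective bundles, and of degrees modulo $p$ over a $p$-special field, is modeled on Rost's chain lemma [R2].

We will lift an algebra together with one of its elements. A **pair** over $R$ is an algebra $A/R$ in $\mathcal A_{e,p^2}$ with an element $y\in A$ such that $y^p\in R^*$. Liftability of pairs is defined as for algebras, and Lemma 2 holds for pairs with the same proof. Set
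$$A^{(1)}=\{x\in A: yx=\zeta xy\}.$$
Any $x\in A^{(1)}$ is conjugate to $\zeta x$. Its reduced characteristic polynomial therefore has the form $f_x(\lambda^p)$, where
$$f_x(\lambda)=\lambda^p+s_1(x)\lambda^{p-1}+\dots+s_p(x).$$
In particular, if $A/k$ is a division algebra, then $k(x^p)$ has degree $1$ or $p$ over $k$.

Suppose $E/R$ is étale of rank $p$, and $E\to A$ is an algebra map whose image commutes with $y$. The torus $G_E=R_{E/R}(\mathbb G_m)/\mathbb G_m$ acts on $(A,y)$ by conjugation. We can thus twist by a class $\gamma\in H^1(R,G_E)$ and obtain $(A_\gamma,y)$. The centralizer of $E$ is fixed pointwise, so it is also a subalgebra of $A_\gamma$. Twisting $A_\gamma$ by $-\gamma$ returns $A$.

Up to sign, $[A_\gamma]-[A]$ is the boundary of $\gamma$ in $H^2(R,\mathbb G_m)$. This class is killed by $p$, because the norm of $E$ restricts to the $p$th power on $\mathbb G_m$. So $(A_\gamma,y)$ is again a pair when $R$ is local. When $R=k$ is a field, the boundary identifies $H^1(k,G_E)$ with $\operatorname{Br}(E/k)$.

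**Lemma 5.** *Let $(A,y)$ be a pair over a field $k$. Let $x\in A^{(1)}$ be such that $E=k[x^p]$ is a field of degree $p$, and let $\gamma\in H^1(k,G_E)$. Then $(A,y)$ is liftable if and only if $(A_\gamma,y)$ is liftable.*

*Proof.* Since $x$ centralizes $E$, it also lies in $A_\gamma^{(1)}$. The situation is therefore symmetric, and one implication suffices. Let $T$ be local with residue field $k$, and let $(A',y')$ be a lift of $(A,y)$ to $T$.

Conjugation by $y'$ decomposes $A'$ into eigenspaces, so $x$ lifts to some $x'\in A'^{(1)}$. The polynomial $f_{x'}$ reduces to $f_x$, which is the minimal polynomial of $x^p$ and is separable. Hence $E'=T[\lambda]/(f_{x'})$ is an étale lift of $E$. It maps to $A'$ by $\lambda\mapsto x'^p$, with image commuting with $y'$. It remains to lift $\gamma$ to $H^1(T,G_{E'})$, since we can then twist $(A',y')$.

We use a transfer argument, in the spirit of the prime degree case [S]. Let $S$ be the fixed ring of a $p$-cycle in the $S_p$-Galois closure of $E'/T$. Then $S/T$ is étale of rank $(p-1)!$, and $E'\otimes_TS$ is cyclic over $S$, say with generator $\sigma$. Over $S$, the map $g\mapsto\sigma(g)/g$ identifies $G_{E'}$ with the norm one torus.

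Put $\bar S=S\otimes_Tk$. The norm sequence gives compatible maps $S^*\to H^1(S,G_{E'})$ and $\bar S^*\to H^1(\bar S,G_E)$. The second is onto by Hilbert's Theorem 90. Also $S^*\to\bar S^*$ is onto, since $S$ is finite over the local ring $T$. So the restriction of $\gamma$ to $\bar S$ lifts to $S$. Corestriction commutes with base change, and therefore $(p-1)!\,\gamma$ lifts to $T$. As $p\gamma=0$, the class $\gamma$ lifts as well. ∎

Next we list the pairs that can be lifted directly. For $q=p$ or $p^2$, write $(a,b)_q$ for the symbol algebra generated by $\mathbf i,\mathbf j$ with $\mathbf i^q=a$, $\mathbf j^q=b$ and $\mathbf{ij}=\omega^{p^2/q}\mathbf{ji}$.

The field $\Omega_d$ has a Henselian valuation $v$ with residue field $K$ and value group $\mathbb Z^d$. The order is lexicographic, with the last coordinate dominant. If $A/\Omega_d$ is a division algebra of degree $p^2$, then
$$v(x)=v(\operatorname{Nrd}x)/p^2$$
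is a valuation on $A$ ([TW], Chapter 1). For nonzero $x\in A^{(1)}$ all roots of $f_x$ have value $p\,v(x)$, and so
$$v(s_i(x))\ge ip\,v(x)\qquad(1\le i\le p-1).\tag{1}$$

**Lemma 6.** *Let $(A,y)$ be a pair over a field $k$, and suppose $a=y^p$ is not a $p$th power in $k$. Then $(A,y)$ is liftable in each of the following cases.*

*(a) $A$ is not a division algebra.*

*(b) There is an $x\in A^{(1)}$ with $x^{p^2}\in k^*$.*

*(c) $k=\Omega_d$, the algebra $A$ is a division algebra, and there is a nonzero $x\in A^{(1)}$ for which all the inequalities (1) are strict.*

*Proof.* By the Skolem–Noether theorem, the pair is determined up to isomorphism by $A$ and $a$.

In case (a), we have $A\cong(a,1)_p\otimes D$ with $D$ of degree $p$. In case (b) with $x^p=c\in k$, we have $A\cong(a,c)_p\otimes D$. In both situations we lift the two entries of the symbol, and we lift $D$ by Theorem 1.

To finish (b), we may assume that $A$ is a division algebra and $E=k(x^p)$ has degree $p$. Put $b=x^{p^2}$ and $B=(a,b)_{p^2}$, with generators $\mathbf i,\mathbf j$. Identify $k(\mathbf j^p)$ with $E$ by $\mathbf j^p\mapsto x^p$. The centralizer of $E$ in $A$ is generated by $y,x$, and its centralizer in $B$ is generated by $\mathbf i^p,\mathbf j$. Both are isomorphic to $(a,x^p)_p$ over $E$. Thus $[A]-[B]\in\operatorname{Br}(E/k)$. It follows that $(B,\mathbf i^p)$ is a pair and that $(A,y)$ is one of its twists. By Lemma 5, applied with the element $\mathbf j$, we need only lift $(B,\mathbf i^p)$.

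Let $T$ be local with residue field $k$. If $e=p^2$, arbitrary lifts $a',b'\in T$ of $a,b$ will do. If $e=p$, then $(a,b)_p$ is split, so $a=N_{E/k}(g)$ for some $g\in E^*$. Lift $b$ to $b'$, lift $g$ to a unit $g'$ of $T[\lambda]/(\lambda^p-b')$, and let $a'$ be the norm of $g'$. The $p$th power of $(a',b')_{p^2}$ is Brauer equivalent to $(a',b')_p$, which is split. This proves (b).

In case (c) put $c=x^p$. Since $f_x(c)=0$ and $v(s_p(x))=p^2v(x)$, we have $c^p=-s_p(x)(1+\mu)$ with $\mu\in k(c)$ and $v(\mu)>0$. By Hensel's lemma, $1+\mu=\nu^{p^2}$ for some $\nu\in k(c)$. This $\nu$ commutes with $x$ and $y$, so (b) applies to $x\nu^{-1}$. ∎

Our last preparation relates valuations to divisors. Let $K$ be $p$-special, and let $X$ be a smooth projective integral $K$-variety with function field $k$. By a **branch** of $k$ we mean a $K$-embedding $\iota:k\to\Omega_d$, for some $d$. The valuation $v\circ\iota$ has residue field $K$, so its center on $X$ is a $K$-point.

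For a divisor $D$ on $X$, choose a local equation $g$ at this center and put
$$D(\iota)=v(\iota g)\in\mathbb Z^d.$$
This is additive in $D$ and compatible with dominant pullback. If $D$ is effective, then $D(\iota)\ge0$, with strict inequality exactly when the center lies on $D$.

Let $D^\circ$ be obtained from $D$ by deleting the components that have no $K$-point. Then $D^\circ(\iota)=D(\iota)$ for every branch. Every closed point of a deleted component has degree divisible by $p$. So replacing $D$ by $D^\circ$ changes no intersection number modulo $p$.

**Lemma 7.** *Every $K$-point of $X$ is the center of a branch. Moreover, suppose the support of $D$ has strict normal crossings.*

*(a) If $D(\iota)\in p\mathbb Z^d$ for every branch $\iota$, then all coefficients of $D^\circ$ are divisible by $p$.*

*(b) If $D(\iota)\ge0$ for every branch $\iota$, then $D^\circ$ is effective.*

*Proof.* Let $P\in X(K)$, and choose regular parameters $\tau_1,\dots,\tau_j$ at $P$. The completed local ring is $K[[\tau_1,\dots,\tau_j]]\subset\Omega_j$, which gives a branch $\iota$ centered at $P$. We can choose the parameters so that $D$ has local equation $\prod\tau_i^{m_i}$. Then $D(\iota)=(m_1,\dots,m_j)$, which proves (a). Any given component through $P$ can be taken to be $\tau_j=0$, which proves (b). ∎

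To arrange normal crossings we use Gabber's theorem ([IT], Theorem 2.1). Since $K$ is $p$-special of characteristic not $p$, it takes the following form. *Given a projective integral $K$-variety and a proper closed subset, there is a surjective generically finite morphism of degree prime to $p$ from a smooth projective integral $K$-variety, under which the preimage of the subset is a divisor with strict normal crossings.* We call such a morphism an **alteration**. By normalizing first, we can require the new function field to contain any given extension of $k$ of degree prime to $p$. In characteristic 0, normalization and resolution of singularities suffice.

*Proof of Theorem 4.* Let $K$ be $p$-special and let $A/K$ be a division algebra in $\mathcal A_{e,p^2}$. A maximal subfield of $A$ is separable, and the Galois group of its normal closure is a $p$-group. It therefore contains a cyclic extension of $K$ of degree $p$. Write this extension as $K(y)$, with $y^p=a\in K$. We will prove that $(A,y)$ is liftable. Suppose it is not.

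Let $k/K$ be finitely generated. Call a pair $(B,y)$ over $k$, with $y^p=a$, **obstructed** if $(B\otimes_\iota\Omega_d,y)$ fails to be liftable for every branch $\iota$ of $k$. The pair $(A,y)$ is obstructed by Lemma 2(b). An obstructed pair remains obstructed over any finitely generated extension of $k$.

Let $(B,y)$ be obstructed and let $\iota$ be a branch. Note that $a$ is not a $p$th power in $\Omega_d$. By Lemma 6(a), $B\otimes_\iota\Omega_d$ is a division algebra. Write $v_\iota$ for the resulting valuation on $B$. For nonzero $x\in B^{(1)}$, Lemma 6(c) shows that equality holds in (1) for some $i$ prime to $p$. Since also $p^2v_\iota(x)\in\mathbb Z^d$, we obtain
$$p\,v_\iota(x)\in\mathbb Z^d.\tag{2}$$

We claim that for each $j=0,\dots,p-1$ there exist

- a smooth projective integral $K$-variety $X$ of dimension $j$,
- an obstructed pair $(B,y)$ over $k=K(X)$ and a nonzero $x\in B^{(1)}$,
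- a divisor $\Lambda$ on $X$,

such that
$$\Lambda(\iota)=p\,v_\iota(x)\ \text{ for every branch }\iota,\qquad (\Lambda^j)\not\equiv0\pmod p.\tag{3}$$
These conditions survive pullback by an alteration, which multiplies $(\Lambda^j)$ by its degree.

For $j=0$ take $X=\operatorname{Spec}K$, $B=A$ and $\Lambda=0$, so that $(\Lambda^0)=1$. A nonzero $x\in A^{(1)}$ exists by Skolem–Noether. Its value is zero on every branch because $\operatorname{Nrd}x\in K^*$.

Now suppose the data are given for some $j\le p-2$. By (3), $X$ has a zero-cycle of degree prime to $p$. So it has a $K$-point, and $k$ has a branch. Consequently $B$ is a division algebra, and Lemma 6(b) shows that $x^p\notin k$. Thus $E=k(x^p)$ has degree $p$. After an alteration we may assume that $E/k$ is cyclic, say $E=k(z)$ with $z^p\in k$.

The element $y$ commutes with $E$. It is not in $E$, because it does not commute with $x$. So $k(y,z)$ is Galois over $k$ with group $(\mathbb Z/p)^2$. By Skolem–Noether there is a $u\in B^*$ with
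$$yu=uy,\qquad zu=\zeta uz.$$
Both $x$ and $ux$ lie in $B^{(1)}$, so (2) gives $v(\iota\operatorname{Nrd}u)\in p\mathbb Z^d$ for every branch. After another alteration, Lemma 7(a) shows that $\Xi=\frac1p(\operatorname{div}\operatorname{Nrd}u)^\circ$ is a divisor with integer coefficients. It satisfies
$$\Xi(\iota)=p\,v_\iota(u).$$

Let $m\in\{1,\dots,p-1\}$, to be chosen shortly. Let $t$ be an indeterminate, and put $k'=k(t)$ and $w=t^{1/p}$. Let $\rho$ be the automorphism of $k(w)/k'$ with $\rho(w)=\zeta^{-m}w$. Define $B'$ to be the fixed ring of $\operatorname{Int}(z)\otimes\rho$ in $B\otimes_kk(w)$.

The element $z$ has order $p$ in $G_E(k)$, so $(B',y)$ is the twist of $(B\otimes_kk',y)$ by a class in $H^1(k',G_E)$. For every branch $\iota$ of $k'$, the algebra $E\otimes_\iota\Omega_d$ is a field, since it lies in the division algebra $B\otimes_\iota\Omega_d$. Lemma 5 over $\Omega_d$ therefore shows that $(B',y)$ is obstructed.

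The algebra $B'$ contains $x$, $y$, $z$ and $h=wu^m$. Put
$$x'=(1+h)x\in B'^{(1)}.$$
Let $\iota$ be a branch of $k'$, and use the same letter for its restriction to $k$. Reduced norms in $B'$ can be computed in $B\otimes_kk(w)$. Hence $x$ has the same value in $B'$ as in $B$, and
$$p\,v_\iota(h)=v(\iota t)+m\,\Xi(\iota).$$
The elements $1+h$ and $1+\zeta^mh$ are conjugate by $z$, so they have the same value. Both $1$ and $h$ are $F$-linear combinations of them. It follows that $v_\iota(1+h)=\min(0,v_\iota(h))$. Therefore
$$p\,v_\iota(x')=\Lambda(\iota)+\min\bigl(0,\ v(\iota t)+m\,\Xi(\iota)\bigr).\tag{4}$$

Let $\pi:X'\to X$ be the $\mathbb P^1$-bundle with function field $k'$ defined as follows. Over an open set where $\Xi$ has equation $g$, its fiber coordinate is $tg^m$. Let $S_0$ and $S_\infty$ be the disjoint sections on which this coordinate is $0$ and $\infty$. The last term of (4) is $-S_\infty(\iota)$. So the divisor
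$$\Lambda'=\pi^*\Lambda-S_\infty$$
satisfies the first condition of (3) for $x'$.

We have $\operatorname{div}t=S_0-S_\infty-m\pi^*\Xi$. Restricting to $S_\infty\cong X$, we see that $\Lambda'$ restricts to the class of $\Lambda+m\Xi$. Also $(\pi^*\Lambda)^{j+1}=0$, since $\dim X=j$. Hence
$$\Lambda'^{\,j+1}=(\Lambda'-\pi^*\Lambda)\sum_{i=0}^j\Lambda'^{\,i}(\pi^*\Lambda)^{j-i},$$
and taking degrees gives
$$(\Lambda'^{\,j+1})=-\sum_{i=0}^{j}\bigl((\Lambda+m\Xi)^i\cdot\Lambda^{j-i}\bigr).\tag{5}$$
The right side is a polynomial in $m$ with integer coefficients and degree at most $j\le p-2$. Its constant term is $-(j+1)(\Lambda^j)$, which is prime to $p$. It thus has at most $p-2$ roots modulo $p$. Choose $m\in\{1,\dots,p-1\}$ that is not a root. This completes the induction and proves the claim.

Finally, take the data for $j=p-1$. Let $I$ be the set of $i\in\{1,\dots,p-1\}$ with $s_i(x)\ne0$. After an alteration, we may assume that $\Lambda$ and the divisors of these $s_i(x)$ are supported on one divisor with strict normal crossings. For $i\in I$ put
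$$H_i=\bigl(\operatorname{div}s_i(x)-i\Lambda\bigr)^\circ.$$
Then $H_i(\iota)=v(\iota s_i(x))-ip\,v_\iota(x)$ for every branch. By (1) and Lemma 7(b), each $H_i$ is effective. Moreover
$$\Bigl(\Lambda^{p-1-|I|}\cdot\prod_{i\in I}H_i\Bigr)\equiv(\Lambda^{p-1})\prod_{i\in I}(-i)\not\equiv0\pmod p.$$

The left side is the degree of a zero-cycle supported on $\bigcap_{i\in I}H_i$ ([Fu], Chapter 2), where the empty intersection means $X$. As $K$ is $p$-special, this intersection contains a $K$-point. Let $\iota$ be a branch centered there. Then $H_i(\iota)>0$ for $i\in I$, while $s_i(x)=0$ for the remaining $i<p$. So all the inequalities (1) are strict in $B\otimes_\iota\Omega_d$. By Lemma 6(c) the pair $(B\otimes_\iota\Omega_d,y)$ is liftable, although $(B,y)$ is obstructed.

This contradiction shows that $(A,y)$, and hence $A$, is liftable. ∎

Using the second case of Theorem 1 at the prime 2, one sees that Theorem 4 also holds for $n=8m$, with $m$ odd and cube-free, provided $4\nmid e$.

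We have not proved that $Z(F,p^2,r)$ is retract rational for odd $p$, because the argument uses extensions of degree prime to $p$ throughout. Nor does the method reach general algebras of degree $p^3$. There the polynomial $f_x$ has degree $p^2$, and the constant term of (5) already vanishes modulo $p$ at the $p$th step.

## References

[B] Belmans, P., *The generic division algebra of degree 5 has rational center*, arXiv:2612.01836 (2026).

[BL] Bessenrodt, C., and Le Bruyn, L., *Stable rationality of certain $PGL_n$-quotients*, Invent. Math. **104** (1991), 179–199.

[BS] Berele, A., and Saltman, D.J., *The centers of generic division algebras with involution*, Israel J. Math. **63** (1988).

[CT] Colliot-Thélène, J.-L., *Une remarque sur la $p$-rétractibilité*, note on the author's web page.

[Fo] Formanek, E., *The center of the ring of $4\times4$ generic matrices*, J. Algebra **62** (1980), 304–319.

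[Fu] Fulton, W., *Intersection Theory*, 2nd ed., Springer, Berlin, 1998.

[IT] Illusie, L., and Temkin, M., Exposé X in *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque **363–364** (2014); arXiv:1207.3648.

[J] Jarden, M., *On ample fields*, Arch. Math. **80** (2003), 475–477.

[LN] Saltman, D.J., *Lectures on Division Algebras*, Amer. Math. Soc., Providence, RI, 1999.

[M1] Merkurjev, A.S., *Versal torsors and retracts*, Transform. Groups **25** (2020).

[M2] Merkurjev, A.S., *Unramified elements in cycle modules*, J. London Math. Soc. **78** (2008), 51–64.

[R1] Rost, M., *Chow groups with coefficients*, Doc. Math. **1** (1996), 319–393.

[R2] Rost, M., *Norm varieties and algebraic cobordism*, Proc. ICM (Beijing, 2002), Vol. II, 77–85.

[RS] Rowen, L.H., and Saltman, D.J., *Prime to $p$ extensions of division algebras*, Israel J. Math. **78** (1992), 197–207.

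[S] Saltman, D.J., *Retract rational fields and cyclic Galois extensions*, Israel J. Math. **47** (1984), 165–215.

[S1] Saltman, D.J., *The Brauer group and the center of generic matrices*, J. Algebra **97** (1985), 53–67.

[S2] Saltman, D.J., *$H^3$ and generic matrices*, J. Algebra **195** (1997), 387–422.

[ST] Saltman, D.J., and Tignol, J.-P., *Generic algebras with involution of degree $8m$*, J. Algebra **258** (2002), 535–542; arXiv:math/0102228.

[T] Tignol, J.-P., *Algèbres indécomposables d'exposant premier*, Adv. Math. **65** (1987), 205–228.

[TW] Tignol, J.-P., and Wadsworth, A.R., *Value Functions on Simple Algebras, and Associated Graded Rings*, Springer, Cham, 2015.
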